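\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\NRD}{\operatorname{NRD}}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\BoolBCK}{\operatorname{BoolBCK}}
\newcommand{\lett}{\operatorname{let}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cat}{\mathbin{\|}}
\newcommand{\gen}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{A Boolean CSP Has Linear Non-redundancy\\ If and Only If It Is Balanced}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The non-redundancy $\NRD(R,n)$ of a relation $R$ is the largest number of $R$-constraints on $n$ variables none of which follows from the others. All relations known to have linear non-redundancy embed into a relation with a Mal'tsev polymorphism, and it has been conjectured that there are no others. We prove this conjecture for Boolean relations of every arity: $\NRD(R,n)=O(n)$ if $R$ is balanced, and $\NRD(R,n)/n\to\infty$ otherwise. Over larger domains, we prove that linear non-redundancy forces a (possibly infinite) Mal'tsev embedding for every pairwise connected relation, and that it forces the five-term Catalan identities for every relation.

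\smallskip
The lower bounds come from a new family of instances. These are coset hypergraphs of finite groups, built by a recursion in which each generator records the state of the group on the other generators. They are non-redundant for every relation that violates a pattern produced by repeated reflection. We obtain such a pattern from a failed Catalan identity by eliminating coordinates one at a time. The bounds exceed $n$ by a very slowly growing factor, so they do not classify near-linear non-redundancy.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Every graph has a reweighted subgraph of near-linear size that approximates all of its cuts~\cite{BK96}. Kogan and Krauthgamer~\cite{KK15} asked which other constraint satisfaction problems (CSPs) can be compressed in this way, and Brakensiek and Guruswami~\cite{BG25} reduced the question to a combinatorial parameter called \emph{non-redundancy}. This parameter was introduced by Bessiere, Carbonnel and Katsirelos~\cite{BCK20} to study the learning of CSPs from queries. It also lies behind the known kernelization algorithms~\cite{CJP20,LW20,Car22} and governs the streaming complexity of satisfiability~\cite{SV26}.

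Fix a relation $R\subseteq D^r$ over a finite domain. An instance of $\CSP(R)$ is non-redundant if each constraint has an assignment that violates it and satisfies all the others. We write $\NRD(R,n)$ for the largest number of constraints in such an instance on $n$ variables. For a nontrivial relation it is at least $\lfloor n/r\rfloor$, and the basic classification problem is to decide when it is $O(n)$.

Sufficient conditions come from algebra. Chen, Jansen and Pieterse~\cite{CJP20} call a Boolean relation \emph{balanced} if it contains every $0/1$ vector of the form $t_1-t_2+\dots+t_m$, where $m$ is odd and $t_1,\dots,t_m\in R$. Such relations are defined by linear equations over some $\Z/q\Z$ and have linear non-redundancy. Over any domain, the same bound holds if $R$ embeds into a finite relation with a Mal'tsev polymorphism~\cite{LW20,BCK20}. Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlstr\"om~\cite{BGJ25} showed that $R$ has a possibly infinite Mal'tsev embedding exactly when it obeys a family of \emph{Catalan identities}, and that for Boolean $R$ this is the same as being balanced. They name the classification of (near) linear non-redundancy as the central open question of the area.

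These conditions have been conjectured to be necessary; see~\cite{BGJ26,BGP26}. The difficulty is a shortage of lower bounds. The existing ones come from gadget reductions that start from disjunctions or from graphs of high girth~\cite{Car22,BG25,BGJ25,BGJ26}. They do not reach even the five non-identity $3\times3$ permutation matrices. For this unbalanced relation, known as $\BoolBCK$, the bounds reported in~\cite{BCG26} are $\Omega(n)$ and $\widetilde O(n^{3/2})$.

\subsection{Our Contributions}

\subsubsection{The Boolean Classification}

Our main result settles the conjecture over the Boolean domain.

\begin{theorem}\label{thm:boolean}
Let $R\subseteq\{0,1\}^r$. If $R$ is balanced, then $\NRD(R,n)=O(n)$. Otherwise $\NRD(R,n)=\omega(n)$.
\end{theorem}

The first half is the known upper bound. The second half has no restriction on the arity or on the length of the alternating sum that leaves $R$.

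\subsubsection{Larger Domains}

We deduce Theorem~\ref{thm:boolean} from a result for all finite domains. Following the literature on satisfiable CSPs~\cite{BKM24}, call a nonempty relation $R$ \emph{pairwise connected} if, for all $i\ne j$, any two tuples of $R$ are joined by a sequence in $R$ whose consecutive tuples agree in coordinate $i$ or in coordinate $j$. A nonempty Boolean relation has this property once repeated and negated copies of coordinates are removed.

\begin{theorem}\label{thm:connected}
If $R$ is pairwise connected and has no Mal'tsev embedding, finite or infinite, then $\NRD(R,n)=\omega(n)$.
\end{theorem}

The method also applies to some relations that are not pairwise connected. The five-term Catalan identities define a predicate $\Cat_5$ whose non-redundancy is singled out in~\cite{BGJ26} as an essential case of the classification. We show that it is superlinear, in the following general form.

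\begin{theorem}\label{thm:cat5}
If a relation $R$ over a finite domain is not preserved by the five-term Catalan pattern, then $\NRD(R,n)=\omega(n)$.
\end{theorem}

\subsubsection{A General Lower Bound}

All three theorems rest on one criterion. Call a function $x\colon\{0,1\}^k\to D$ \emph{mirrored} if $k\ge1$ and its two halves $x(0,\cdot)$ and $x(1,\cdot)$ are either equal or both mirrored. A \emph{mirror} for $(R,t)$ is a function $f\colon\{0,1\}^k\to D^r$ such that $f(0,\dots,0)=t$, all other values lie in $R$, and each of the $r$ coordinates of $f$ is mirrored.

\begin{theorem}\label{thm:mirror}
If $t\notin R$ and $(R,t)$ has a mirror, then $\NRD(R,n)=\omega(n)$.
\end{theorem}

The cube patterns of~\cite{BGJ25} are the mirrors in which each coordinate is independent of some fixed bit. In a general mirror, the bit that a coordinate ignores may depend on the earlier bits.

Two limits of these results should be kept in mind. We prove only that $\NRD(R,n)/n$ tends to infinity, and not a bound $n^{1+\varepsilon}$. Also, for non-Boolean relations that are not pairwise connected, the full conjecture remains open.

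\subsection{Technical Highlights}

\paragraph{From mirrors to instances.}
A mirror describes a hypergraph built from one edge by repeated doubling, as in iterated Cauchy--Schwarz arguments~\cite{HHR16,Man21,BM26}. In this hypergraph one edge has a witness and every vertex has degree two. We need every edge to have a witness and the degrees to be large. We therefore take the edges to be the elements of a finite group with $r$ generators of order $d$, and the vertices to be the cosets of the cyclic subgroups they generate. By symmetry one witness suffices.

The witness computes the bits of the mirror in order. The first bit is read off a retraction of the group, and the role of a generator at later stages depends on that bit. So we split each generator into many, tagged by the state of the group on the other generators. The delicate point is that the tags must not create group elements that escape all the tests, since each of these would be a second violated constraint. We isolate a property that prevents this and that survives the splitting. Retractions and the content of a group element also play a central role in the construction of Auinger, Bitterlich and Otto~\cite{ABO22}. We borrow these notions, but our construction is self-contained.

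\paragraph{From nested cancellation to mirrors.}
One coordinate is easy to mirror: append a second half that agrees with the first in that coordinate. All later additions must then come from the relation formed by the cubes that are already mirrored in that coordinate. We show that a large part of this new relation is again pairwise connected. It contains every value in which the entries cancel in pairs of opposite parity, after a suitable extension. Each eliminated coordinate uses up one level of cancellation, so we need a cube whose entries cancel within blocks, whose blocks cancel within larger blocks, and so on.

\paragraph{From Catalan identities to nested cancellation.}
The remaining step is to find such a cube in which the missing tuple $t$ occurs only once. We show that a word witnessing a failed Catalan identity is itself the missing tuple in a failed Catalan identity, for a relation whose tuples are words. This can then be iterated. The proof combines a commutator argument with an identity obtained from idempotent ultrafilters.

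\subsection*{Organization}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:groups} proves Theorem~\ref{thm:mirror}. Sections~\ref{sec:elim} and~\ref{sec:catalan} construct mirrors, and Section~\ref{sec:main} derives the other three theorems. Section~\ref{sec:concl} lists open problems.

\section{Preliminaries}\label{sec:prelim}

For $R\subseteq D^r$ we write $D_i=\{y_i:y\in R\}$. An assignment that violates only the constraint $e$ is a \emph{witness} for $e$.

\subsection{Catalan Consequences and Embeddings}

The \emph{reduction} of a word is obtained by deleting pairs of equal adjacent letters until none remain. It does not depend on the order of the deletions. A word \emph{cancels} if its reduction is empty. A word $f$ over $D^r$ has coordinate words $f_1,\dots,f_r$ over $D$, and we call $f$ \emph{closed} if they all cancel.

A tuple $t$ is a \emph{Catalan consequence} of $R$ if some word $t\,t_1\cdots t_m$ with $t_1,\dots,t_m\in R$ is closed. In that case the $i$th entry of $t$ lies in $D_i$ for every $i$. The relation $R$ is preserved by the five-term Catalan pattern if it contains all its consequences with $m=5$.

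A \emph{Mal'tsev embedding} of $R$ is a relation $S\subseteq E^r$, with $E\supseteq D$ and $S\cap D^r=R$, that is closed under an operation $\varphi$ satisfying $\varphi(x,x,y)=\varphi(y,x,x)=y$. We use the following known results.

\begin{fact}\label{fact:known}
\leavevmode
\begin{enumerate}
\item[(a)] A relation has a possibly infinite Mal'tsev embedding if and only if it contains all its Catalan consequences. A Boolean relation has this property if and only if it is balanced \cite[Section~6]{BGJ25}.
\item[(b)] A balanced Boolean relation has non-redundancy $O(n)$ \cite{CJP20,LW20,BCK20}.
\end{enumerate}
\end{fact}

\subsection{Cubes}

A \emph{$k$-cube} over a set $X$ is a function $\{0,1\}^k\to X$. We call $k$ its \emph{level} and the points of $\{0,1\}^k$ its \emph{cells}. A cell is even or odd according to its Hamming weight, and the all-zero cell is the \emph{origin}. For $k$-cubes $f$ and $g$, let $f\cat g$ be the $(k+1)$-cube with halves $f$ and $g$. Longer expressions associate to the left. If $f$ is a cube over $D^r$, then $f_i$ is its $i$th coordinate, a cube over $D$.

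The \emph{$l$-blocks} of a $k$-cube are obtained by fixing its first $k-l$ bits. Thus a $k$-cube is also a $(k-l)$-cube whose entries are $l$-cubes. To \emph{insert} an $l$-cube $u$ into $f$, where $l$ is at most the level of $f$, is to replace every $l$-block $b$ of $f$ by $b\cat u$. This does not change the entry at the origin. The following facts are immediate by induction on the level.
\begin{enumerate}
\item[(M1)] Constant cubes of positive level are mirrored. So is the entrywise image of a mirrored cube under any map.
\item[(M2)] A cube is mirrored if all its $l$-blocks are mirrored, or if it is mirrored as a cube of $l$-blocks.
\item[(M3)] Inserting a mirrored cube into a mirrored cube gives a mirrored cube.
\end{enumerate}

A \emph{mirror matching} of $\{0,1\}^k$, for $k\ge1$, is either the perfect matching that flips the first bit or a union of mirror matchings of the two halves. A cube is mirrored exactly when it is constant on each pair of some mirror matching. Flipping any one fixed bit is a mirror matching.

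\begin{definition}
A cube is \emph{zero-sum} if each value occurs in equally many even and odd cells. It has \emph{type} $(k_1,\dots,k_n)$ if all its $k_1$-blocks are zero-sum and, as a cube of $k_1$-blocks, it has type $(k_2,\dots,k_n)$. Every cube has the empty type.
\end{definition}

Both properties pass to entrywise images, and from $f$ and $g$ to $f\cat g$.

\section{From Mirrors to Non-redundant Instances}\label{sec:groups}

In this section we prove Theorem~\ref{thm:mirror}. Fix an integer $d\ge2$, which will be the degree of the instance.

\subsection{Systems of Groups}

A partial map $\pi$ between alphabets acts on words letter by letter, erasing the letters on which it is undefined. We write $p^{-a}$ for the word $p$ with the letter $a$ erased, and $p|_N$ for $p$ with all letters outside $N$ erased. We abbreviate $A\setminus\{a\}$ to $A-a$.

\begin{definition}
A \emph{system} $G$ assigns to each finite alphabet $A$ a finite group $G[A]$ and a surjective monoid homomorphism $p\mapsto[p]$ from $A^*$ to $G[A]$. We require that every letter has order $d$, and that $[p]=[q]$ implies $[\pi p]=[\pi q]$ for every partial map $\pi$ between finite alphabets.
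\end{definition}

Partial maps therefore induce homomorphisms. For words over $B\subseteq A$, equality in $G[B]$ is the same as equality in $G[A]$. The \emph{content} of $g\in G[A]$ is
\[
c(g)=\{a\in A:g^{-a}\ne g\},
\]
and $c(p)$ means $c([p])$. Erasing the other letters one at a time shows that $c(g)$ is the smallest alphabet over which $g$ can be written. Hence $c(\pi g)\subseteq\pi(c(g))$, the set $\{g:c(g)\subseteq N\}$ is a subgroup, and a partial map that fixes each letter of $c(g)$ fixes $g$.

\begin{definition}
A system is \emph{certified} if, for every word $p$ and every $a\in c(p)$, there is a prefix $p'a$ of $p$ with $c\bigl((p')^{-a}\bigr)\subseteq c(p)$.
\end{definition}

\subsection{An Initial System}

Call a word \emph{centered} if each of its nonempty contiguous subwords has a letter that occurs in that subword exactly once. Such words are familiar from centered colorings and tree-depth~\cite{NO12}. By induction on $|A|$, a centered word over $A$ has length less than $2^{|A|}$. Let $\cT(A)$ be the set of these words. Our first system records nested letter counts along them, in the style of iterated Fox derivatives.

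\begin{lemma}\label{lem:initial}
There is a certified system.
\end{lemma}

\begin{proof}
A \emph{shape} over $A$ is a finite nonempty prefix-closed set $S\subseteq A^*$. For $u\in S$, put $S/u=\{w:uw\in S\}$. By recursion on the length of the longest word of $S$, let $V(S)$ be the free $\Z/d\Z$-module with a basis element $\gen{a,v}$ for each $a\in S\cap A$ and $v\in V(S/a)$. This module is finite. The \emph{view} of $p=p_1\cdots p_m$ is
\[
v_S(p)=\sum_{j:\ p_j\in S}\bigl\langle p_j,\ v_{S/p_j}(p_1\cdots p_{j-1})\bigr\rangle\in V(S).
\]
Let $\lett(v)$ be the union of $\{a\}\cup\lett(w)$ over the basis elements $\gen{a,w}$ with nonzero coefficient in $v$. Every letter of $\lett(v_S(p))$ occurs in $p$. Two further properties follow by the same recursion.

\begin{enumerate}
\item[(V1)] For each word $x$ there is a bijection $L_x$ of $V(S)$ with $v_S(xp)=L_x(v_S(p))$ for all $p$. It applies the basis permutation $\gen{a,w}\mapsto\gen{a,L_xw}$ and then adds $v_S(x)$.
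\item[(V2)] Let $\pi$ be a partial map from $A$ to $A'$, and let $S'$ be a shape over $A'$. Suppose that $S$ contains every word $u$ over the domain of $\pi$ with $\pi u\in S'$. Define a linear map $\pi_*\colon V(S)\to V(S')$ by sending $\gen{a,w}$ to $\gen{\pi a,\pi_*w}$ if $\pi a$ is defined and lies in $S'$, and to $0$ otherwise. Then $v_{S'}(\pi p)=\pi_*v_S(p)$ and $\lett(\pi_*v)\subseteq\pi(\lett(v))$. The recursion applies because the hypothesis passes to the pair $S/a$, $S'/\pi a$.
\end{enumerate}

\emph{The groups.} Write $\cT=\cT(A)$ and set $[p]=[q]$ if $v_\cT(p)=v_\cT(q)$. By (V1), $[p]=[q]$ if and only if $[xp]=[xq]$. Also
\[
v_\cT(pa)=v_\cT(p)+\gen{a,v_{\cT/a}(p)}.
\]
Since $\cT/a\subseteq\cT$, property (V2) shows that $v_\cT(p)$ determines the right side. So the classes form a finite left-cancellative monoid, which is a group. As $aa$ is not centered, $v_\cT(a^j)=j\gen{a,0}$, and $a$ has order $d$. Finally, if $u$ is a word over the domain of $\pi$ and $\pi u$ is centered, then $u$ is centered. By (V2) we have a system.

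\emph{Content.} We claim that $c(p)=\lett(v_\cT(p))$. If $a\notin c(p)$, then $v_\cT(p)=v_\cT(p^{-a})$, so $a\notin\lett(v_\cT(p))$. Conversely, the map $\pi_*$ for erasing $a$ fixes every $v$ with $a\notin\lett(v)$.

\emph{Certification.} Let $a\in c(p)$. Follow a chain of nested basis elements with nonzero coefficients in $v_\cT(p)$ until the letter $a$ first appears. The letters on the chain form a centered word $ua$, where $u$ avoids $a$. A basis element with nonzero coefficient in a view comes from at least one position of the word. So the last element of the chain is $\gen{a,v_{\cT/ua}(p')}$ for some prefix $p'a$ of $p$, and $\lett(v_{\cT/ua}(p'))\subseteq c(p)$.

For every $w\in\cT(A-a)$ the word $uaw$ is centered, because a contiguous subword either contains the unique $a$ or lies within $u$ or $w$. So (V2) applies to the erasure of $a$, with $S=\cT/ua$ and $S'=\cT(A-a)$. It gives $c((p')^{-a})\subseteq c(p)$.
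\end{proof}

\subsection{Tagging the Generators}

\begin{lemma}\label{lem:refine}
For every certified system $G$ there is a certified system $G^+$, with classes $[p]^+$ and content $c^+$, that has the following description. For an alphabet $A$ and a word $p=p_1\cdots p_m$, put
\[
\widetilde A=\{(a,h):a\in A,\ h\in G^+[A-a]\},\qquad
\widetilde p=(p_1,h_1)\cdots(p_m,h_m),\qquad
h_j=[(p_1\cdots p_{j-1})^{-p_j}]^+ .
\]
Then:
\begin{enumerate}
\item[(a)] $[p]^+=[q]^+$ if and only if $[\widetilde p]=[\widetilde q]$ in $G[\widetilde A]$;
\item[(b)] $c^+(p)$ is the set of first components of the letters in $c(\widetilde p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The groups.} We use (a) as a definition, by recursion on the size of the alphabet. Suppose the groups are defined, and compatible with partial maps, for alphabets of size less than $n$. Let $\pi$ be a partial map from $A$ to $A'$, both of size at most $n$. For $a$ in its domain, let $\pi_a$ be the partial map from $A-a$ to $A'-\pi a$ that applies $\pi$ and then erases $\pi a$. Put $\widetilde\pi(a,h)=(\pi a,\pi_ah)$. Comparing tags gives
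\begin{equation}\label{eq:natural}
\widetilde{\pi p}=\widetilde\pi\,\widetilde p .
\end{equation}
So $[p]^+=[q]^+$ implies $[\pi p]^+=[\pi q]^+$. In particular $[p]^+$ determines $[p^{-a}]^+$. Since $\widetilde{pa}=\widetilde p\,(a,[p^{-a}]^+)$, it also determines $[pa]^+$. Next, $\widetilde{xp}=\widetilde x\,\theta_x(\widetilde p)$, where $\theta_x$ is the permutation $(a,h)\mapsto(a,[x^{-a}]^+h)$ of $\widetilde A$. This permutation induces an automorphism of $G[\widetilde A]$, so $[xp]^+=[xq]^+$ if and only if $[p]^+=[q]^+$. As before, the classes form a finite group. The word $a^j$ is tagged as $(a,1)^j$, so $a$ has order $d$.

\emph{Proof of (b).} Say that $(a,h)$ lies \emph{over} $a$. We first record a consequence of the certification of $G$.
\begin{quote}
$(*)$ If $(b,h)\in c(\widetilde p)$, then $p$ has a prefix $p'b$ such that, for $q=(p')^{-b}$, we have $h=[q]^+$ and every first component in $c(\widetilde q)$ is a first component in $c(\widetilde p)$.
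\end{quote}
Indeed, choose a prefix $\widetilde{p'}\,(b,h)$ of $\widetilde p$ with $c\bigl((\widetilde{p'})^{-(b,h)}\bigr)\subseteq c(\widetilde p)$. Let $\pi$ erase $b$. Then $\widetilde\pi$ erases $(b,h)$ and preserves the first components of the letters it keeps. By~\eqref{eq:natural}, it sends $(\widetilde{p'})^{-(b,h)}$ to $\widetilde q$, which proves $(*)$.

If $a\notin c^+(p)$, then $[\widetilde p]=[\widetilde{p^{-a}}]$, so $c(\widetilde p)$ has no letter over $a$. We prove the converse by induction on $|A|$. Suppose $c(\widetilde p)$ has no letter over $a$, and let $(b,h)\in c(\widetilde p)$. By $(*)$ and the induction hypothesis for $A-b$, we have $h^{-a}=h$. Thus, if $\delta$ is the partial map from $A$ to $A$ that erases $a$, then $\widetilde\delta$ fixes every letter of $c(\widetilde p)$. So it fixes $[\widetilde p]$, and~\eqref{eq:natural} gives $[p^{-a}]^+=[p]^+$.

\emph{Certification.} By (b), statement $(*)$ says that $G^+$ is certified.
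\end{proof}

\subsection{Constructing the Witnesses}

Let $G_0$ be the system of Lemma~\ref{lem:initial}, and put $G_k=G_{k-1}^+$.

\begin{lemma}\label{lem:witness}
Let $N\subseteq A$ be finite alphabets, and let $x_a$ be a mirrored $k$-cube for each $a\in A\setminus N$. There is a map $\sigma\colon G_k[A]\to\{0,1\}^k$ such that, for all $g$:
\begin{enumerate}
\item[(i)] $\sigma(g)$ is the origin if and only if $c(g)\subseteq N$;
\item[(ii)] $\sigma(ga)=\sigma(g)$ for $a\in N$;
\item[(iii)] $x_a(\sigma(ga))=x_a(\sigma(g))$ for $a\notin N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $k$, for all alphabets at once. No $0$-cube is mirrored, so for $k=0$ we have $N=A$ and there is nothing to prove.

For $k\ge1$, let $M$ consist of $N$ and the letters $a$ for which $x_a$ has equal halves. Put $\beta(g)=0$ if $c(g|_M)\subseteq N$, and $\beta(g)=1$ otherwise. Then $\beta(ga)=\beta(g)$ if $a\in N$ or $a\notin M$. For $a\notin M$ we also have $\beta(g)=\beta(g^{-a})$.

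Form $\widetilde A$ as in Lemma~\ref{lem:refine}, and let $\widetilde M$ be the set of letters over $M$. To each $(a,h)\notin\widetilde M$ assign the half $x_a(\beta(h),\cdot)$, which is a mirrored $(k-1)$-cube. The induction hypothesis, with $\widetilde M$ in place of $N$, gives a map $\sigma'$ on $G_{k-1}[\widetilde A]$. For $g$ represented by the word $p$, define
\[
\sigma(g)=\bigl(\beta(g),\ \sigma'([\widetilde p])\bigr).
\]

By Lemma~\ref{lem:refine}(b), the second component is the origin exactly when $c(g)\subseteq M$. In that case $g|_M=g$, so $\beta(g)=0$ exactly when $c(g)\subseteq N$. This proves (i).

Multiplying $g$ by $a$ appends the letter $(a,g^{-a})$ to $\widetilde p$. If $a\in M$, the second component does not change. This gives (ii), and it gives (iii) for $a\in M\setminus N$, since $x_a$ then ignores the first bit. If $a\notin M$, the first component stays equal to $\beta(g^{-a})$, and (iii) is the corresponding property of $\sigma'$ for the letter $(a,g^{-a})$.
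\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
Let $f$ be a mirror of level $k$. Put $H=G_k[\{a_1,\dots,a_r\}]$, and apply Lemma~\ref{lem:witness} with $N=\emptyset$ and $x_{a_i}=f_i$. Let $C_i$ be the subgroup generated by $a_i$. Take a variable for each pair $(i,gC_i)$, and for each $g\in H$ impose $R$ on $\bigl((1,gC_1),\dots,(r,gC_r)\bigr)$.

For $g_0\in H$, give the variable $(i,gC_i)$ the value $f_i(\sigma(g_0^{-1}g))$. This is well defined by (iii). The constraint of $g$ receives the tuple $f(\sigma(g_0^{-1}g))$. By (i), this tuple is $t$ if $g=g_0$ and lies in $R$ otherwise. So the constraints are distinct and the instance is non-redundant.

It has $n_0=r|H|/d$ variables and $dn_0/r$ constraints. Disjoint copies give $\NRD(R,n)\ge\lfloor n/n_0\rfloor\,dn_0/r$. Hence $\liminf_n\NRD(R,n)/n\ge d/r$, and $d$ was arbitrary.
\end{proof}

\section{From Zero-Sum Cubes to Mirrors}\label{sec:elim}

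In this section $R$ is pairwise connected and has arity $r\ge2$. We prove the following statement. The entries of $f$ need not lie in $R$, which is important for the induction.

\begin{theorem}\label{thm:elim}
Let $f$ be a cube over $D_1\times\dots\times D_r$ whose coordinates all have the same type $(k_1,\dots,k_{r-2})$. Then some sequence of insertions of cubes over $R$ makes every coordinate of $f$ mirrored.
\end{theorem}

Fix $z\in R$. We also write $z$ for a constant cube with this value. Let $\cK$ be the set of cubes over $R$ whose first coordinate is mirrored. Fix a map $s\colon D_1\to R$ with $s(\alpha)_1=\alpha$ and $s(z_1)=z$. For a tuple $y$ put $y^\circ=s(y_1)$, and extend this entrywise to cubes. Then $F\cat F^\circ\in\cK$ for every cube $F$ over $R$.

\subsection{Realizing Values}

A \emph{context} for level $k$ is a sequence $\lambda=(u^1,\dots,u^l)$ of members of $\cK$ of levels $k,k+1,\dots,k+l-1$. For a $k$-cube $f$ of tuples, put $\lambda f=f\cat u^1\cat\cdots\cat u^l$. For a $k$-cube $x$ over $D_i$, define $\lambda_ix$ in the same way, using the $i$th coordinates of the $u^j$. If $f\in\cK$, then $\lambda f\in\cK$.

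\begin{lemma}\label{lem:realize}
Let $k\ge1$, and suppose we are given finitely many pairs $(i,x)$, where $i\ne1$ and $x$ is a $k$-cube over $D_i$. There is a context $\lambda$ such that, for each pair, $\lambda_ix=g_i$ for some $g\in\cK$. If all the cubes $x$ are zero-sum, then the members of $\lambda$ and the cubes $g$ can be chosen zero-sum.
\end{lemma}

\begin{proof}
First consider one pair. The bipartite graph between $D_1$ and $D_i$ with an edge $(y_1,y_i)$ for each $y\in R$ is connected. So for each $\alpha\in D_i-z_i$ there are $P(\alpha),Q(\alpha)\in R$ such that $P(\alpha)_i=\alpha$, $P(\alpha)_1=Q(\alpha)_1$, and $Q(\alpha)_i$ is closer to $z_i$ than $\alpha$ is. Put $P(z_i)=Q(z_i)=z$.

We use induction on the largest distance from an entry of $x$ to $z_i$. If it is zero, take the empty context and $g=z$. Otherwise put $p=P\circ x$ and $q=Q\circ x$. By induction there are a context $\lambda$ and $g\in\cK$ with $g_i=\lambda_iq_i$. The cube $(\lambda p)\cat(\lambda q)$ lies in $\cK$, because $p_1=q_1$. Its $i$th coordinate is $(\lambda_ix)\cat g_i$. So the context $\lambda$ followed by $g$ works for $x$. If $x$ is zero-sum, then so are $p$ and $q$, and by induction so are all the other cubes used.

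For several pairs, treat them in turn. If $\lambda$ is the context found so far, apply the first part to the next cube $\lambda_ix$ and obtain a context $\mu$. Append $\mu$ to $\lambda$, and replace each earlier $g$ by $\mu g$.
\end{proof}

\subsection{Diagonal Moves}

Let $f\in\cK$. Choose a mirror matching on whose pairs $f_1$ is constant, and a pair of this matching whose two cells carry the same tuple. A \emph{diagonal move} replaces this tuple, in both cells, by any other tuple of $R$. The result lies in $\cK$, and the move is reversible.

To \emph{pad} $f$ is to replace it by $f\cat z$. Write $f\simeq g$ if $f$ and $g$ can be padded repeatedly until they are joined by diagonal moves. This is an equivalence relation on $\cK$, since a diagonal move on $f$ is also one on $f\cat z$.

\begin{lemma}\label{lem:diagonal}
Every zero-sum $f\in\cK$ satisfies $f\simeq z$.
\end{lemma}

\begin{proof}
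For any cube $F$ over $R$, put $\Lambda(F)=F\cat F^\circ\in\cK$. Call a cell of $F$ \emph{empty} if its tuple $y$ satisfies $y=y^\circ$, and \emph{occupied} otherwise.

First, $g\simeq\Lambda(g)$ for every $g\in\cK$. To see this, take a mirror matching for $g_1$ and use it on both halves of $g\cat z$. The cube $g^\circ$ is constant on its pairs, so diagonal moves turn the second half into $g^\circ$.

Next, the following three operations on $F$ preserve the class of $\Lambda(F)$.
\begin{enumerate}
\item \emph{Change the tuple in an empty cell, keeping the cell empty.} This is a diagonal move for the matching that flips the first bit of $\Lambda(F)$.
\item \emph{Add a new direction, with all new cells empty.} Indeed, $\Lambda(F)\simeq\Lambda(\Lambda(F))=\Lambda(F\cat F^\circ)$.
\item \emph{Fill or clear an edge in a safe direction.} Here a direction is \emph{safe} if no edge in that direction joins two occupied cells with different tuples. To fill an edge is to put the same tuple on its two empty ends, and clearing is the reverse. To carry this out, first use operation~1 to make $F_1$ constant on every edge in the given direction. The first coordinate of $\Lambda(F)$ is then invariant under flipping the corresponding bit. One diagonal move in each half of $\Lambda(F)$ now makes the change.
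\end{enumerate}

Start with $F=f$. For each tuple $y\ne y^\circ$, let $X_y$ be the set of cells that carry $y$. It has equally many even and odd cells.

We separate these sets, treating the tuples $y$ in turn. Add two new directions, with unit vectors $e$ and $e'$. For every $u\in X_y$, fill the edge $\{u+e,\,u+e+e'\}$ with $y$. Then, for every $u\in X_y$, clear the edge $\{u,u+e\}$. In each phase the only edges in the direction used that have two occupied ends are the ones named, so the direction is safe. The effect is to translate $X_y$ by $e+e'$.

After this, different tuples occupy different parallel copies of the original cube. All original directions are therefore safe, and they remain so if we use only the tuple $y$ in the copy that holds $y$. In such a copy, choose occupied cells of opposite parity at minimum distance, and a shortest path between them. Its interior is empty, since an occupied interior cell would give a closer pair. The path has an even number of cells. Fill its interior in consecutive pairs, and then clear the whole path in consecutive pairs. This removes the two chosen cells.

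Repeating this empties every cell, and operation~1 then turns $\Lambda(F)$ into $z$.
\end{proof}

\subsection{Eliminating the Coordinates}

\begin{proof}[Proof of Theorem~\ref{thm:elim}]
We use induction on $r$. First replace $f$ by $f\cat f^\circ$. This is an insertion of a cube over $R$. It makes the first coordinate mirrored and preserves the common type. All later insertions will use members of $\cK$, so by (M3) the first coordinate stays mirrored.

If $r=2$, Lemma~\ref{lem:realize} gives a context $\lambda$ and $g\in\cK$ with $g_2=\lambda_2f_2$. Both coordinates of $(\lambda f)\cat g$ are mirrored.

Let $r\ge3$. Apply Lemma~\ref{lem:realize} to all $k_1$-blocks of $f_2,\dots,f_r$, which are zero-sum. We obtain a context $\lambda$ and finitely many zero-sum cubes $g\in\cK$. Append enough constant cubes $z$ to $\lambda$, and pad each $g$ accordingly. By Lemma~\ref{lem:diagonal}, we may then assume that every $g$ is joined to $z$ by diagonal moves, at a common level $k$.

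Let $R'$ be the set of all $k$-cubes joined to $z$ by diagonal moves. Through its coordinates $2,\dots,r$, it defines a relation of arity $r-1$ whose values are $k$-cubes over $D$. This relation is pairwise connected. Indeed, fix $i\ne j$. A diagonal move from $y$ to $y'$ can be split along a path in $R$ whose consecutive tuples agree in coordinate $i$ or $j$. The intermediate cubes lie in $R'$, and consecutive ones agree in coordinate $i$ or $j$.

Now replace every $k_1$-block $b$ of $f$ by $\lambda b$. This is a sequence of insertions of members of $\cK$. Regard the result as a cube of $k$-blocks. For $i\ge2$, its $i$th coordinate has type $(k_2,\dots,k_{r-2})$, and its entries are $i$th coordinates of members of $R'$. By induction, insertions of cubes over $R'$ make these $r-1$ coordinates mirrored as cubes of blocks. By (M2) they are then mirrored. Also by (M2), each inserted cube over $R'$ is a member of $\cK$, as required.
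\end{proof}

\section{From Catalan Consequences to Zero-Sum Cubes}\label{sec:catalan}

We continue to assume that $R$ is pairwise connected of arity $r\ge2$, and we fix $z\in R$. The following theorem supplies the input for Theorem~\ref{thm:elim}.

\begin{theorem}\label{thm:nested}
Let $t$ be a Catalan consequence of $R$. For every $n\ge0$ there is a cube, with $t$ at the origin and tuples of $R$ in all other cells, whose coordinates have a common type $(k_1,\dots,k_n)$.
\end{theorem}

\subsection{An Identity for Templates}

Let $L$ be a positive even integer. A \emph{template} is a word $T$ over $R\cup\{v_1,\dots,v_L\}$ whose reduction is $v_1\cdots v_L$, where the $v_j$ are variables. For a word $f$ of $L$ tuples, $T(f)$ is the result of substituting its $j$th letter for $v_j$. It has the same reduction as $f$. For $x\in D_i^L$, define $T_i(x)$ by substituting $x$ and replacing each constant by its $i$th entry. Thus $T(f)_i=T_i(f_i)$.

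\begin{lemma}\label{lem:templates}
There are templates $T^1,\dots,T^l$ and integers $c_1,\dots,c_l$ with sum $1$ such that, for every $i$ and every cancelling $x\in D_i^L$,
\[
\sum_a c_a\bigl(T^a_i(x)-T^a_i(z_i^L)\bigr)=0
\]
in the free Abelian group on the words over $D_i$.
\end{lemma}

The proof adapts the ultrafilter proof of the Hales--Jewett theorem~\cite{BBH94}. We use the following standard facts~\cite{HS12}. The ultrafilters on a semigroup $S$ form a semigroup $\beta S$, in which $X\in p$ and $Y\in q$ imply $XY\in pq$. A homomorphism of semigroups induces a homomorphism by push-forward. In particular, $\beta P$ is a subsemigroup of $\beta S$ when $P$ is a subsemigroup of $S$. Idempotents exist, and they are ordered by $p\le q$ if $pq=qp=p$. Below each idempotent there is a minimal one. If $p$ is a minimal idempotent, then $p(\beta S)p$ is a group with identity $p$.

\begin{proof}
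Let $P_0$ and $P$ be the semigroups of cancelling words over $R$ and over $R\cup\{v\}$. Choose a minimal idempotent $e$ of $\beta P_0$, and a minimal idempotent $\hat e\le e$ of $\beta P$. Substituting a tuple of $R$ for $v$ fixes $e$. So it sends $\hat e$ to an idempotent of $\beta P_0$ below $e$, which must be $e$.

Put $\alpha=\hat ev\hat e$. Then $\alpha\alpha$ lies in the group $\hat e(\beta P)\hat e$. Let $\gamma$ be its inverse, and put $\bar\alpha=\alpha\gamma$. Then $\alpha\bar\alpha=\hat e$. The element $\bar\alpha\alpha$ is an idempotent of the same group, so it also equals $\hat e$. Both $\alpha$ and $\bar\alpha$ are unchanged by multiplication by $\hat e$ on either side, and both are concentrated on words with reduction $v$. Hence, renaming the variable in each factor, we obtain an ultrafilter concentrated on templates:
\[
\cU=\alpha(v_1)\,\bar\alpha(v_2)\cdots\alpha(v_{L-1})\,\bar\alpha(v_L).
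\]

Fix $i$, and let $e_i$ be the projection of $e$ to coordinate $i$. For $b\in D_i$, substitute $b$ for $v$ and project the constants to coordinate $i$. Since $b$ is the $i$th entry of a tuple of $R$, this sends $\hat e$ to $e_i$. It sends $\alpha$ and $\bar\alpha$ to elements $\alpha_b$ and $\bar\alpha_b$ that are mutually inverse with identity $e_i$. The push-forward of $\cU$ under $T\mapsto T_i(x)$ is $\alpha_{x_1}\bar\alpha_{x_2}\cdots\bar\alpha_{x_L}$. For every cancelling $x$, including $x=z_i^L$, this product equals $e_i$.

Now let $m(T)$ be the vector with components $T_i(x)-T_i(z_i^L)$, indexed by the finitely many pairs $(i,x)$ in the lemma. If the lemma fails, the vectors $m(T)$ have a common nonzero class modulo the subgroup generated by their differences. So some homomorphism $\chi$ to $\R/\Z$ takes the same nonzero value on all $m(T)$. We can write
\[
\chi(m(T))=\sum_{(i,x)}\Bigl(\chi_{i,x}\bigl(T_i(x)\bigr)-\chi_{i,x}\bigl(T_i(z_i^L)\bigr)\Bigr)
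\]
for functions $\chi_{i,x}$ with values in the compact group $\R/\Z$. Along $\cU$, both terms of each summand tend to the limit of $\chi_{i,x}$ along $e_i$. So $\chi(m(T))$ tends to zero, a contradiction.
\end{proof}

\subsection{Lifting a Catalan Consequence}

Let $R^{[L]}$ be the set of cancelling words of length $L$ over the alphabet $R$. We regard it as an $r$-ary relation over $D^L$.

\begin{lemma}\label{lem:lift}
Let $t\,t_1\cdots t_m$ be closed, with $t_1,\dots,t_m\in R$. For all sufficiently large even $L$, the relation $R^{[L]}$ is pairwise connected, and the word $t\,t_1\cdots t_m\,z\cdots z$ of length $L$ is a Catalan consequence of $R^{[L]}$.
\end{lemma}

\begin{proof}
All words of tuples in this proof are over $R\cup\{t\}$. This relation is pairwise connected, since each entry of $t$ is shared with a tuple of $R$. We identify a word $f$ with $fzz$, and a word $x$ over $D_i$ with $xz_iz_i$. Distinct words of the same length are never identified. Let $o$ be the empty word, which is identified with $z^L$.

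\emph{Swaps.} A \emph{swap} replaces a word $u\,yy\,w$ by $u\,y'y'\,w$. It is an \emph{$i$-swap} if $y_i=y'_i$. The swaps $yyx\to xxx\to xyy$ move a doubled letter to the right. So any word can be turned into its reduction followed by copies of $z$, using no new letter other than $z$. Hence words with the same reduction are joined by swaps. For any $i\ne j$, a swap splits into $i$-swaps and $j$-swaps, and these avoid $t$ if $y,y'\in R$. In particular, $R^{[L]}$ is pairwise connected.

\emph{The groups.} In the free group on the cancelling words over $D_i$, let $F_i$ be the subgroup generated by the elements $xo^{-1}$. It is free on those with $x\ne o$. For a closed word $f$, put
\[
\gen f=(f_1o^{-1},\dots,f_ro^{-1})\in F_1\times\dots\times F_r .
\]
Let $\Gamma$ be generated by the elements $\gen g$, where $g$ is a cancelling word over $R$. We claim that $\gen f\in\Gamma$ for every closed $f$.

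The claim implies the lemma. For $f=t\,t_1\cdots t_m$, it gives a product that starts with $fo^{-1}$, continues with factors $go^{-1}$ and $og^{-1}$, and is trivial in every coordinate. Pad all these words to length $L$ and drop the exponents. The resulting sequence is a closed word that exhibits $f$ as a Catalan consequence of $R^{[L]}$.

We prove the claim for the projection to each set $I$ of at least two coordinates, by induction on $|I|$.

\emph{Two coordinates.} We show that $\Gamma$ projects onto $F_i\times F_j$. Call $g$ good if this projection contains both $(g_io^{-1},1)$ and $(1,g_jo^{-1})$. For a cancelling word $g$ over $R$ the projection contains their product, so either one suffices. The word $o$ is good, and $i$-swaps and $j$-swaps within $R$ preserve goodness. So all cancelling words over $R$ are good. Every cancelling word over $D_i$ is the $i$th coordinate of one of them, and likewise for $j$. This proves surjectivity.

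Now let $|I|\ge3$. From here on, all groups and elements are projected to $I$.

\emph{Step 1: $\Gamma$ contains the $r$th derived subgroup of every $F_i$.} For each $j\in I-i$, take any $a_j\in F_i$ and choose an element of $\Gamma$ with $a_j$ in coordinate $i$ and $1$ in coordinate $j$. The iterated commutator of these elements is trivial outside coordinate $i$. So $\Gamma$ contains the $(|I|-1)$th term of the lower central series of $F_i$, and hence its $r$th derived subgroup. This is a standard argument for subdirect products~\cite{BM09}.

\emph{Step 2: $\gen f$ normalizes $\Gamma$ for every closed $f$.} By induction, for each $i\in I$ some $\gamma\in\Gamma$ agrees with $\gen f$ outside coordinate $i$. On elements that are trivial in coordinate $i$, conjugation by $\gen f^{\pm1}$ equals conjugation by $\gamma^{\pm1}$. Since $\Gamma$ projects onto $F_i\times F_j$, it is generated by its elements that are trivial in coordinate $i$ or in coordinate $j$. This proves the step, and we may now compute with the elements $\gen f$ modulo $\Gamma$.

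\emph{Step 3: if closed words $f,f'$ have the same reduction, then $\gen f\equiv\gen{f'}$ modulo $\Gamma$.} It suffices to treat an $i$-swap with $i\in I$, from $f=u\,yy\,w$ to $f'=u\,y'y'\,w$. The word $uw$ is closed. By induction, outside coordinate $i$ we have
\[
\gen{uw}=\prod_a\gen{g_a}^{\varepsilon_a}
\]
for some signs $\varepsilon_a$ and cancelling words $g_a$ over $R$. Pad all these words and $o$ to a common length. For a word $g$, let $g^y$ be the result of placing $yy$ after its first $|u|$ letters.

If $g$ is a cancelling word over $R$, then $\gen{g^y}\in\Gamma$ for all $y\in R\cup\{t\}$. This is clear for $y\in R$. For $y=t$, note that each coordinate of $g^y$ depends only on the same coordinate of $y$. Since $t\,t_1\cdots t_m$ is closed, we get $\gen{g^t}\gen{g^{t_1}}^{-1}\gen{g^{t_2}}\cdots\gen{g^{t_m}}^{-1}=1$. Therefore
\[
\gamma^y=\Bigl(\prod_a\bigl(\gen{g_a^y}\gen{o^y}^{-1}\bigr)^{\varepsilon_a}\Bigr)\gen{o^y}\in\Gamma .
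\]
In each coordinate, $g\mapsto g^y$ is a substitution of free generators. So $\gamma^y$ agrees with $\gen f$ outside coordinate $i$. Likewise $\gamma^{y'}$ agrees with $\gen{f'}$ there. In coordinate $i$ we have $\gamma^y=\gamma^{y'}$ and $\gen f=\gen{f'}$, because $y_i=y'_i$. Hence $(\gamma^y)^{-1}\gen f=(\gamma^{y'})^{-1}\gen{f'}$.

\emph{Step 4: descending the derived series.} Let $F_{i,L}\le F_i$ be generated by the elements $xo^{-1}$ with $x$ of length $L$. Take the templates of Lemma~\ref{lem:templates}, and let $L'$ be their largest length. Define a homomorphism $\Theta_i\colon F_{i,L}\to F_{i,L'}$ by
\[
\Theta_i(xo^{-1})=\prod_a\bigl(T_i^a(x)\,T_i^a(z_i^L)^{-1}\bigr)^{c_a}.
\]
By Lemma~\ref{lem:templates}, its image lies in the commutator subgroup of $F_{i,L'}$. So it maps the $n$th derived subgroup into the $(n+1)$th, for every $n\ge0$. Let $\Theta$ be the product of the $\Theta_i$. For a closed word $f$ of length $L$, Steps~2 and~3 give
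\[
\Theta\gen f=\prod_a\bigl(\gen{T^a(f)}\gen{T^a(z^L)}^{-1}\bigr)^{c_a}\equiv\gen f^{\sum_ac_a}=\gen f\pmod\Gamma .
\]
Thus $\Theta$ maps the group generated by closed words of length $L$ into the group generated by closed words of length $L'$, and it preserves classes modulo $\Gamma$. Apply $r$ such maps in succession, choosing each for the current length. The result is congruent to $\gen f$, and each of its coordinates lies in the $r$th derived subgroup. By Step~1 it lies in $\Gamma$. So $\gen f\in\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nested}]
We use induction on $n$, for all relations at once. For $n=0$, take the $0$-cube $t$. For $n\ge1$, apply Lemma~\ref{lem:lift} with $L=2^k$ large, and let $w=t\,t_1\cdots t_mz\cdots z$. By induction there is a cube with $w$ at the origin and words of $R^{[L]}$ elsewhere, whose coordinates have a common type $(k_2,\dots,k_n)$.

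Identify the positions $1,\dots,L$ with the cells of $\{0,1\}^k$, so that odd positions are even cells and position $1$ is the origin. A cancelling word becomes a zero-sum $k$-cube, since each deletion removes one odd and one even position. Our cube of words thus becomes a cube of tuples whose coordinates have type $(k,k_2,\dots,k_n)$. It has $t$ at the origin and tuples of $R$ elsewhere.
\end{proof}

\section{Proofs of the Main Results}\label{sec:main}

\subsection{Pairwise Connected and Boolean Relations}

\begin{proof}[Proof of Theorem~\ref{thm:connected}]
By Fact~\ref{fact:known}(a), $R$ has a Catalan consequence $t\notin R$. This forces $r\ge2$. Take the cube of Theorem~\ref{thm:nested} with $n=r-2$, and apply Theorem~\ref{thm:elim} to it. Insertions keep $t$ at the origin and add only tuples of $R$, so the result is a mirror for $(R,t)$. Now apply Theorem~\ref{thm:mirror}.
\end{proof}

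\begin{proof}[Proof of Theorem~\ref{thm:boolean}]
The upper bound is Fact~\ref{fact:known}(b). If $R$ is not balanced, it has a Catalan consequence $t\notin R$. Suppose pairwise connectivity fails for coordinates $i$ and $j$. Then the projection of $R$ to them is $\{00,11\}$ or $\{01,10\}$. So on $R$, coordinate $j$ is a fixed bijective function of coordinate $i$. The same holds for $t$, since its entries are the reductions of the coordinate words of $t_1\cdots t_m$. After deleting coordinate $j$, the tuple $t$ is therefore still a Catalan consequence outside the relation.

Repeat until the relation is pairwise connected. The previous proof gives a mirror. Restoring the deleted coordinates gives a mirror for $(R,t)$ by (M1), and Theorem~\ref{thm:mirror} applies.
\end{proof}

\subsection{The Five-Term Catalan Pattern}

\begin{proof}[Proof of Theorem~\ref{thm:cat5}]
Let $t_0t_1\cdots t_5$ be closed, with $t_0\notin R$ and $t_1,\dots,t_5\in R$. Each coordinate word is constant on the pairs of one of the five non-crossing matchings
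\[
\eta_1=01|23|45,\quad\eta_2=12|34|05,\quad\rho_1=01|25|34,\quad\rho_2=03|12|45,\quad\rho_3=05|14|23 .
\]
Regard each matching as the map that sends a point to its pair. By (M1) and Theorem~\ref{thm:mirror}, it suffices to find a cube over $\{0,\dots,5\}$, with $0$ at the origin only, whose image under each of the five maps is mirrored.

For $\eta_1$ and $\eta_2$ alone, the $3$-cube $P=(0,1,5,4,5,2,5,3)$ works, where cells are listed in lexicographic order. Write a map $w$ from $\{0,\dots,5\}$ to itself as the string $w(0)\cdots w(5)$. Call $w$ \emph{admissible} if each of $\eta_1\circ w$ and $\eta_2\circ w$ is constant on the pairs of $\eta_1$ or on the pairs of $\eta_2$. For admissible $w$, the images of $w\circ P$ under $\eta_1$ and $\eta_2$ are mirrored, by (M1).

Let $Q_0$ be the set of strings over $\{1,\dots,5\}$ that are constant on the pairs of $\eta_1$ or on the pairs of $\eta_2$. Put $Q=Q_0\cup\{112332,\,322344,\,543345\}$. All strings of $Q$ are admissible, and so is the identity $012345$. Regard a string $w$ as the triple $(\rho_1\circ w,\rho_2\circ w,\rho_3\circ w)$. In the table below, each string on the left has the same $i$th coordinate as the string in column $\rho_i$.
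\[
\begin{array}{c|ccc}
 &\rho_1&\rho_2&\rho_3\\ \hline
012345&112332&322344&543345\\
222332&522335&112332&223333\\
443344&433334&543345&113344\\
533335&543345&433334&522335\\
422334&322344&522335&433334\\
113333&113344&223333&112332\\
223344&223333&113344&322344
\end{array}
\]

The ternary relation $Q$ is pairwise connected. Indeed, any two of the $\rho_i$ form a $6$-cycle, so they connect $\{1,\dots,5\}$. Changing one pair at a time, they therefore connect every string of $Q_0$ to $333333$. By the table, each of the three other strings agrees with members of $Q_0$ in two different coordinates.

The three right-hand columns list the same seven strings. Place the left-hand strings on even cells of a $4$-cube, with the identity at the origin. Place the seven right-hand strings on odd cells, and put $333333$ on the two remaining cells. All three coordinates are zero-sum. Theorem~\ref{thm:elim}, with $r=3$ and type $(4)$, gives a mirror for $(Q,012345)$.

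Replace each entry $w$ of this mirror by the block $w\circ P$. The resulting cube has $0$ at the origin only. Its images under the $\rho_i$ are mirrored as cubes of blocks, and its images under $\eta_1$ and $\eta_2$ have mirrored blocks. By (M2), all five images are mirrored.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that linear equations are the only source of linear non-redundancy over the Boolean domain, and that Mal'tsev embeddings are necessary for all pairwise connected relations. We close with three questions.

\paragraph{Removing pairwise connectivity.}
Does every Catalan consequence have a mirror? By Theorem~\ref{thm:mirror}, a positive answer would make Mal'tsev embeddings necessary for all relations. Section~\ref{sec:groups} makes no connectivity assumption, so the remaining problem concerns only cubes. Theorem~\ref{thm:cat5} solves it for consequences of five tuples.

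\paragraph{The rate of growth.}
Our groups are enormous as a function of the degree $d$. How slowly can $\NRD(R,n)/n$ grow for an unbalanced Boolean relation? In particular, is it always $\Omega(\log n)$?

\paragraph{Near-linear non-redundancy.}
Mirrors in which each coordinate ignores a fixed bit give lower bounds of the form $n^{1+\varepsilon}$~\cite{BGJ25}. Determining which other mirrors do so would be a step toward classifying the CSPs with sparsifiers of size $n^{1+o(1)}$.

\end{document}
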